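\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf 1}
\newcommand{\jj}{\mathbf j}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ent}{\mathrm{ent}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\lto}{\rightsquigarrow}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Iterated Functions of Wigner Matrices]{Matrix Entries and Spectra of Iterated Functions of Wigner Matrices}
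\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the joint limit of the spectra and the entries of matrices built from Wigner matrices by applying functions of the matrix and functions of the individual entries, in any order and any fixed number of times. Two moments suffice. Apart from two trivial directions, every such matrix is the sum of a matrix with semicircular spectrum and a matrix with Gaussian entries. It follows that a convex problem combining a spectral term with an entrywise term reduces to a problem in two real variables. We obtain the limit of $\vartheta(G(N,p))/\sqrt N$, where $\vartheta$ is the Lov\'asz number, for every fixed $p$. We also obtain the sharp thresholds for completion and for robust recovery of a symmetric matrix of rank proportional to $N$ by the nuclear norm with a small ridge term.
\end{abstract}

\maketitle

\section{\bf Introduction}

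Let $W_N$ be a real symmetric $N\times N$ matrix. Suppose that its entries above the diagonal are independent copies of a random variable $w$ with $\E w=0$ and $\E w^2=1$, and that its diagonal entries have bounded second moments. Put $X_N=N^{-1/2}W_N$. As an operator, $X_N$ is described by the semicircle law
\[
d\mu_{sc}(y)=\frac1{2\pi}\sqrt{(4-y^2)_+}\,dy .
\]
As an array of numbers, it is described by the law of $w$.

A function $f(X_N)$ of the operator is again an array. Pizzo, Renfrew and Soshnikov \cite{PRS} identified the law of its entries. If $\E w^4<\infty$ and $f$ is smooth enough, then for $i\ne j$
\begin{equation}\label{prs}
\sqrt N f(X_N)_{ij}\ \longrightarrow\ \alpha(f)\,w+N(0,d^2(f))
\end{equation}
in distribution. The two summands are independent, $\alpha(f)=\int yf\,d\mu_{sc}$, and $d^2(f)=\int f^2d\mu_{sc}-(\int f\,d\mu_{sc})^2-\alpha(f)^2$. The Gaussian case is due to Lytova and Pastur \cite{LP}. The assumptions on $f$ were relaxed in \cite{ORS,ES}.

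There is a mirror image of (\ref{prs}). When a nonlinear function is applied to each off-diagonal entry of a Wishart matrix, the spectrum of the result is that of a multiple of the original matrix plus a free semicircular element. This was shown by Cheng and Singer \cite{CS}. See \cite{PW} for a related model and \cite{SW} for orthogonally invariant matrices.

Each of these theorems handles one passage between the two descriptions. Its output is neither a Wigner matrix nor an invariant matrix, so it cannot be applied again. In this paper we remove that restriction. We construct one limiting object that is both a space of operators and a space of random variables, and is closed under both kinds of functions (Theorem \ref{thm:main}).

The motivation comes from problems in which the data are matrix entries and the constraints are spectral. The Lov\'asz number $\vartheta(G)$ \cite{Lo} is the smallest possible top eigenvalue of a symmetric matrix with ones on the diagonal and at the non-edges of $G$. In 1982 Juh\'asz \cite{Ju} showed that for the random graph $G(N,p)$ it lies, to leading order, between $\frac12\sqrt{N(1-p)/p}$ and $2\sqrt{N(1-p)/p}$. This left open the existence and the value of the limiting constant. For $p=1/2$, Feige and Grinberg \cite{FG} proposed an improved upper bound by combining spectral and entrywise operations, with a heuristic analysis. We also recall a recent announcement of the case $p=1/2$ by A.~Potechin and J.~Xu, based on graph matrices, and we claim no priority for that value of $p$. Theorem \ref{thm:theta} gives the constant for every $p$.

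Matrix completion \cite{CR} and robust principal component analysis \cite{CLMW} are of the same kind. Sharp thresholds are known when the observed entries are replaced by Gaussian linear measurements, or when one of the two structures is moved by a Haar rotation of the whole space of matrices \cite{DGM,MT,ALMT}. For the problems themselves, with rank proportional to $N$, the guarantees known to us lose constants or logarithms. Theorem \ref{thm:rec} shows that the thresholds of the rotated models are the true ones for approximate recovery of symmetric matrices with symmetric spectrum.

Let us explain the idea of the proof. Draw $X_N$ as an edge between two terminals. The off-diagonal part of $X_N^2$ is then a path of length two, and the entrywise product of these two matrices is a triangle. In general, matrix multiplication joins two networks in series, and entrywise multiplication joins them in parallel. We show that the corrections to these two rules are the Wick contractions of free and of classical probability, respectively. Consequently, a network that is not a series connection behaves as a semicircular operator, and a network that is a series connection has Gaussian entries. Every network is of one of these two types. The limiting space therefore splits into an orthogonal sum
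\begin{equation}\label{split}
\cH_0=\cS\oplus\cG
\end{equation}
of a semicircular part and a Gaussian part. In (\ref{prs}), the two summands are the two components of $f(X_N)$.

The splitting acts as an uncertainty principle. Let $K_1$ be a cone defined by the spectrum, and suppose that the projection of a unit semicircular element onto $K_1$ has squared norm $d_1$. Then a unit vector in $K_1$ has at most $d_1$ of its squared norm in $\cS$. In the same way, a unit vector in a cone $K_2$ defined by the entries has at most $d_2$ of its squared norm in $\cG$. So the cones can share a ray only if $d_1+d_2\ge1$. Convex duality in $\cH_0$ supplies the converse, and Theorem \ref{thm:main} carries the solutions back to finite $N$.

Several ingredients have predecessors. The matrices attached to networks are graph matrices in the sense of \cite{AMP}, and are related to the traffics of Male \cite{Ma}. Jones and Pesenti \cite{JP} found a Gaussian basis of tree diagrams for algorithms acting on vectors. Reductions to a few scalar variables are familiar for Gaussian designs \cite{TOH}. In Section \ref{sec:theta} we borrow the use of fresh samples from Gross \cite{Gr}, and the use of Grothendieck's inequality for random graphs from \cite{GV}.

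The results are stated in Section \ref{sec:results}. Section \ref{sec:net} contains the two product formulas, which are the only combinatorial input. Theorem \ref{thm:main} is proved in Section \ref{sec:calc}, and the reduction of convex problems in Section \ref{sec:convex}. Sections \ref{sec:rec} and \ref{sec:theta} treat the two applications and can be read in either order. The standard facts that we use are listed in the Appendix. The letter $C$ denotes constants that do not depend on $N$.

\section{\bf Formulation of Main Results}\label{sec:results}

For $N\times N$ matrices we write
\[
\tr_N=N^{-1}\Tr,\qquad \langle A,B\rangle=\tr_N(A^*B),\qquad \|A\|^2=\langle A,A\rangle,\qquad \nn A^2=\E\|A\|^2 .
\]
Let $J_N$ be the matrix with zero diagonal and all other entries equal to $N^{-1/2}$.

For each pair $i<j$, let $\omega_{ij}=\omega_{ji}=(\omega_{ij}^c)_{c\ge1}$ be a sequence of fair signs, all of them independent. Any family of i.i.d.\ random vectors indexed by pairs can be realized as $u(\omega_{ij})$, so this involves no loss of generality.

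The first theorem involves the following objects, which are constructed in Sections \ref{sec:net} and \ref{sec:calc}.
\begin{itemize}
\item A real Hilbert space $\cH=\R\one\oplus\cH_0\oplus\R\jj$, where $\one$ and $\jj$ are unit vectors.
\item A von Neumann algebra $\cM$ with a faithful normal tracial state $\tau$, and a linear map $\xi\mapsto\xi^\op$ from $\cH$ to the self-adjoint part of $L^2(\cM,\tau)$. This map is isometric on $\R\one\oplus\cH_0$, and $\one^\op=1$, $\jj^\op=0$.
\item A probability space $\Omega$ carrying a copy $\omega$ of $\omega_{12}$, and a linear map $\xi\mapsto\xi^\ent$ from $\cH$ to $L^2(\Omega)$. This map is isometric on $\cH_0\oplus\R\jj$, and $\jj^\ent=1$, $\one^\ent=0$.
\item A notion of convergence $A_N\lto\xi$ of random real symmetric matrices to vectors of $\cH$. It is linear, and is unaffected by errors that tend to zero in $\nn\cdot$.
\end{itemize}

\begin{theorem}\label{thm:main}
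These objects have the following properties.

(i) Every $\xi\in\cH$ is the limit of some sequence of matrices. If $A_N\lto\xi$ and $B_N\lto\eta$, then $\langle A_N,B_N\rangle\to\langle\xi,\eta\rangle$ in $L^1$. One has $I_N\lto\one$ and $J_N\lto\jj$. If $\E u(\omega)^2<\infty$, then the matrix with zero diagonal and entries $N^{-1/2}u(\omega_{ij})$ converges to the vector $\xi\in\cH_0\oplus\R\jj$ with $\xi^\ent=u(\omega)$.

(ii) Let $A_N\lto\xi$, and let $f:\R\to\R$ be Lipschitz. Assume that $\xi\perp\jj$ or that $f$ is bounded. Then $f(A_N)\lto\eta$, where $\eta\in\R\one\oplus\cH_0$ and $\eta^\op=f(\xi^\op)$.

(iii) Let $A^l_N\lto\xi_l$ for $1\le l\le k$, and let $\Theta:\R^k\to\R$ be continuous with at most linear growth. Then the matrix with zero diagonal and entries
\[
N^{-1/2}\,\Theta\big(\sqrt N(A^1_N)_{ij},\dots,\sqrt N(A^k_N)_{ij}\big)
\]
converges to the vector $\eta\in\cH_0\oplus\R\jj$ with $\eta^\ent=\Theta(\xi_1^\ent,\dots,\xi_k^\ent)$.

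(iv) There is an orthogonal decomposition $\cH_0=\cS\oplus\cG$ with the following properties. Orthonormal vectors of $\cS$ are mapped by $\op$ to free standard semicircular elements. Orthonormal vectors of $\cG$ are mapped by $\ent$ to independent standard Gaussian variables, which are independent of $\omega$. If $\E u(\omega)=0$, then the vector $\xi$ in (i) belongs to $\cS$.
\end{theorem}

\begin{remark}
By (i)--(iii), the empirical distribution of the eigenvalues of $A_N$ converges to the law of $\xi^\op$, and that of the off-diagonal entries of $\sqrt NA_N$ converges to the law of $\xi^\ent$. If $X_N\lto x$, then the $\cS$-component of $f(x)$ is $\alpha(f)x$, which gives (\ref{prs}). The fluctuations of diagonal entries, also found in \cite{PRS}, are of lower order in the norm used here.
\end{remark}

\begin{remark}
Consider a finite sequence of operations of types (ii) and (iii), starting from Wigner matrices. By the construction in Section \ref{sec:calc}, a function of operators generated by a subspace $\cS_1\subset\cS$ has its $\cS$-component in $\cS_1$. Likewise, a function of $\omega$ and of a subspace $\cG_1\subset\cG$ has its $\cG$-component in $\cG_1$. Thus each spectral step adds at most one new Gaussian variable, and each entrywise step adds at most one new semicircular element. This is the iterated form of (\ref{prs}) and of its mirror image.
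\end{remark}

We turn to convex problems. Let $M_0=O\Lambda_NO^T$, where $O$ is Haar distributed on the orthogonal group. The diagonal matrices $\Lambda_N$ are deterministic and uniformly bounded, and their spectral distributions converge to a measure $\nu$. Let $u_{ij}=u_{ji}$ be i.i.d.\ copies of a square integrable random vector $u\in\R^k$, independent of $O$.

Fix $\varepsilon>0$, and let $\varphi(y)=\varphi_0(y)+\varepsilon y^2/2$ with $\varphi_0$ convex and Lipschitz. Let $\psi:\R\times\R^k\to\R$ be continuous, with $\psi(0,\cdot)=0$. Assume that $\psi$ is convex and Lipschitz in its first variable, uniformly in the second. For real symmetric $D$, put
\begin{equation}\label{FN}
\cF_N(D)=\tr_N\varphi(M_0+D)+\frac1{N^2}\sum_{i\ne j}\psi(\sqrt ND_{ij},u_{ij}).
\end{equation}

Let $x,s$ be free standard semicircular elements. Denote by $\cL$ the $L^2$-closure of the self-adjoint polynomials in $x,s$ with real coefficients. Let $h=h(x)$ be a nondecreasing function of $x$ with law $\nu$. Let $g$ be a standard Gaussian variable independent of $u$. For $a,b\ge0$ define
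\begin{align*}
\Phi(a,b)&=\inf\big\{\tau\varphi(h+c+as+y):\ c\in\R,\ y\in\cL,\ y\perp1,s,\ \|y\|\le b\big\},\\
\Psi(b,a)&=\inf\big\{\E\psi(c+bg+y,u)+\tfrac\varepsilon2c^2:\ c\in\R,\ y\in L^2(g,u),\ y\perp1,g,\ \|y\|\le a\big\}.
\end{align*}
The first function involves only the spectral term, and the second only the entrywise term.

\begin{theorem}\label{thm:convex}
As $N\to\infty$,
\[
\min_D\cF_N(D)\ \longrightarrow\ \inf_{a,b\ge0}\big(\Phi(a,b)+\Psi(b,a)\big)\quad\text{in probability}.
\]
\end{theorem}

For the first application, assume that $\nu$ is symmetric and that $\nu(\{0\})=1-\rho$, where $0<\rho<1$. Thus $\rho$ is the relative rank of $M_0$. Let $m_{ij}\in\{0,1\}$ have mean $\delta\in(0,1]$. Let $e_{ij}$ have a symmetric law with finite variance and $\P(e_{ij}\ne0)=\kappa\in[0,1)$. Each of the two families is i.i.d.\ over the pairs $i<j$, and $m$, $e$, $O$ are independent.

One observes $Y_{ij}=(M_0)_{ij}+N^{-1/2}e_{ij}$ at the pairs with $m_{ij}=1$. Let $\widehat M$ be a minimizer, over real symmetric $M$, of
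\begin{equation}\label{est}
\tr_N|M|+\frac\varepsilon2\|M\|^2+\frac\lambda{N^{3/2}}\sum_{i\ne j}m_{ij}|M_{ij}-Y_{ij}| .
\end{equation}
If $\kappa=0$, we also allow $\lambda=\infty$, which means that the observed entries are matched exactly. This is the problem solved by singular value thresholding \cite{CCS}. Define
\begin{align*}
d_*(\rho)&=\inf_{t\ge0}\Big\{\rho(2-\rho)+\rho t^2+(1-\rho)\int\big(\sqrt{1-\rho}\,|y|-t\big)_+^2\,d\mu_{sc}(y)\Big\},\\
d_1(\kappa)&=\inf_{t\ge0}\big\{\kappa(1+t^2)+(1-\kappa)\E(|g|-t)_+^2\big\}.
\end{align*}

\begin{theorem}\label{thm:rec}
(i) Suppose that $\delta(1-d_1(\kappa))>d_*(\rho)$. Then there are $\lambda\in(0,\infty)$ and $\varepsilon_0>0$ such that, for each $\varepsilon\in(0,\varepsilon_0]$,
\[
\|\widehat M-M_0\|\to0\quad\text{in probability}.
\]
If $\kappa=0$, one can also take $\lambda=\infty$.

(ii) Suppose that $\delta(1-d_1(\kappa))<d_*(\rho)$. Then for every allowed $\lambda>0$ there are $c,\varepsilon_0>0$ with the following property. For each $\varepsilon\in[0,\varepsilon_0]$, with probability tending to one, every minimizer satisfies $\|\widehat M-M_0\|\ge c$.
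\end{theorem}

\begin{remark}
Since $d_1(0)=0$, the threshold for matrix completion is $\delta=d_*(\rho)$. This is the curve found in \cite{DGM} for square matrices and Gaussian measurements. For $\delta=1$ the threshold is $d_*(\rho)+d_1(\kappa)=1$, as in the rotated model of \cite{ALMT}. Part (i) asserts a vanishing relative error for small $\varepsilon>0$. We do not prove exact recovery for $\varepsilon=0$, and we do not treat rectangular matrices.
\end{remark}

For the second application, fix $p\in(0,1)$. Define $\theta\in(-2,2)$ and $T_\pm$ by
\begin{equation}\label{thetadef}
\int y\,(y-\theta)_+\,d\mu_{sc}(y)=1-p,\qquad T_\pm=\int(y-\theta)_\pm\,d\mu_{sc}(y).
\end{equation}
Here $y_\pm=\max(\pm y,0)$. The first integral decreases strictly from $1$ to $0$ as $\theta$ runs over $[-2,2]$, so $\theta$ is well defined and continuous in $p$.

\begin{theorem}\label{thm:theta}
For every fixed $p\in(0,1)$,
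\[
\frac{\vartheta(G(N,p))}{\sqrt N}\ \longrightarrow\ L(p):=\sqrt{\frac{T_+}{T_-}}\quad\text{in probability}.
\]
\end{theorem}

\begin{remark}
Replacing $p$ by $1-p$ replaces $\theta$ by $-\theta$ and exchanges $T_+$ with $T_-$. Hence
\begin{equation}\label{recip}
L(p)L(1-p)=1,
\end{equation}
and $L(1/2)=1$. Numerically, $L(0.9)\approx0.23$. The ratio $L(p)/\sqrt{(1-p)/p}$ tends to $2$ as $p\to0$ and to $1/2$ as $p\to1$. So each of the two bounds of Juh\'asz becomes sharp at one end of the interval.
\end{remark}

\section{\bf Products of Network Matrices}\label{sec:net}

A \emph{network} is a finite loopless graph with two distinct marked vertices, the left and the right terminal, in which every vertex lies on a simple path between the terminals. Its edges are colored by positive integers. Two vertices may be joined by several edges, provided that their colors differ. Isomorphisms preserve the colors and each of the terminals. We write $v(\alpha)$ for the number of interior (non-terminal) vertices of $\alpha$, and $\alpha^*$ for $\alpha$ with its terminals exchanged.

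The matrix $M_N(\alpha)$ has zero diagonal, and for $i\ne j$
\[
M_N(\alpha)_{ij}=N^{-(v(\alpha)+1)/2}\sum_{\phi}\ \prod_{(\{a,b\},c)}\omega^c_{\phi(a)\phi(b)} .
\]
The product is over the colored edges of $\alpha$. The sum is over the injective labelings $\phi$ of the vertices by $1,\dots,N$ that give the terminals the labels $i$ and $j$. Clearly $M_N(\alpha)^T=M_N(\alpha^*)$.

Let $\cK=\R\one\oplus\cK_0\oplus\R\jj$, where $\cK_0$ is the real Hilbert space having the isomorphism classes of networks as an orthogonal basis, with $\|\alpha\|^2=|\Aut\alpha|$. Finite linear combinations of $\one$, $\jj$ and networks will be called \emph{finite} vectors. Extend $M_N$ to them linearly, with $M_N(\one)=I_N$ and $M_N(\jj)=J_N$. Distinct products of signs are orthonormal, and networks have no isolated vertices. Therefore
\begin{equation}\label{isom}
\nn{M_N(\zeta)}\to\|\zeta\|\quad\text{for every finite }\zeta .
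\end{equation}

We say that $A_N\lto\xi$ if
\[
\limsup_{N\to\infty}\nn{A_N-M_N(\zeta)}\le\|\xi-\zeta\|\quad\text{for every finite }\zeta .
\]
By (\ref{isom}), it is enough that the left side tend to zero along some sequence of finite $\zeta\to\xi$. Limits are unique and linear, and a diagonal argument shows that every vector is a limit. We use the same definition with complex coefficients. The space $\cH$ is the subspace of $\cK$ fixed by the involution $*$, which fixes $\one$ and $\jj$. Limits of real symmetric matrices lie in $\cH$.

All error terms will be estimated by the following lemma.

\begin{lemma}\label{lem:size}
Let $\Gamma$ be a finite loopless colored graph, possibly with repeated edges. Let some of its vertices carry fixed distinct labels, and call the other $n$ vertices free. Delete identical edges in pairs, and suppose that $n_0$ free vertices become isolated. Then the sum over injective labelings of the products of signs has $L^2$-norm $O(N^{(n+n_0)/2})$. It equals $N^{n_0}(1+O(N^{-1}))$ times the corresponding sum for the reduced graph without these $n_0$ vertices.
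\end{lemma}

\begin{proof}
The second assertion holds because signs square to one. The reduced sum has at most $N^{n-n_0}$ terms. A product of signs determines the set of labels of the remaining free vertices, so it occurs at most $(n-n_0)!$ times. The reduced sum therefore has norm $O(N^{(n-n_0)/2})$.
\end{proof}

The series connection $\alpha\circ\beta$ is obtained by identifying the right terminal of $\alpha$ with the left terminal of $\beta$. Call a network \emph{prime} if it is not a series connection. Cutting a network at all vertices that separate its terminals gives its unique factorization $\alpha=\alpha_1\circ\dots\circ\alpha_k$ into primes. Also $|\Aut\alpha|=\prod_l|\Aut\alpha_l|$. Let $\mathcal P$ be the closed span of the prime networks. We have shown that
\begin{equation}\label{fock}
\R\one\oplus\cK_0=\bigoplus_{k\ge0}\mathcal P^{\otimes k}.
\end{equation}
For $\alpha=\alpha_1\circ\dots\circ\alpha_k$ and $\beta=\beta_1\circ\dots\circ\beta_n$ with prime factors, define
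\begin{equation}\label{wick}
\alpha\cdot\beta=\sum_{l=0}^{\min(k,n)}\Big(\prod_{i=1}^l\langle\alpha^*_{k+1-i},\beta_i\rangle\Big)\ \alpha_1\circ\dots\circ\alpha_{k-l}\circ\beta_{l+1}\circ\dots\circ\beta_n .
\end{equation}
The empty series connection is understood to be $\one$.

\begin{lemma}\label{lem:series}
For any two networks, $\nn{M_N(\alpha)M_N(\beta)-M_N(\alpha\cdot\beta)}=O(N^{-1/2})$.
\end{lemma}

\begin{proof}
The $(i,j)$ entry of the product is a sum over pairs of labelings. Group them according to which vertices of $\alpha$ and $\beta$ receive equal labels. This \emph{pattern} is a partial matching between the two vertex sets. It always contains the \emph{middle pair}, formed by the right terminal of $\alpha$ and the left terminal of $\beta$. It matches the two outer terminals with each other exactly when $i=j$.

Fix a pattern with $r$ pairs, and apply Lemma \ref{lem:size} to the glued graph, in which the outer terminals have fixed labels. The number of free vertices is $v(\alpha)+v(\beta)+2-r$ if $i\ne j$, and is larger by one if $i=j$. A matrix of norm $O(1)$ is obtained if the off-diagonal entries have size $N^{-1/2}$ and the diagonal entries have size $1$. Hence, in both cases, the pattern contributes a matrix whose norm $\nn\cdot$ is
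\[
O(N^{(n_0-r+1)/2}).
\]

Let $Q$ be the set of the $n_0$ free vertices that become isolated. An edge can only be canceled by an edge of the other network. So every vertex of $Q$ is a matched pair, and all its neighbors, in either network, are matched as well. If $Q$ contained all the pairs, then it would contain the middle pair and, by connectedness, the left terminal of $\alpha$. That vertex is not free. Thus $n_0\le r-1$, and the patterns with $n_0\le r-2$ contribute $O(N^{-1/2})$.

Suppose that $n_0=r-1$, and let $d$ be the only pair outside $Q$. In either network, a path can enter or leave $Q$ only through $d$.

If $d$ is the middle pair, then $Q$ is empty. Indeed, every interior vertex of $\alpha$ can be reached from its left terminal without passing through its right terminal. This pattern gives $M_N(\alpha\circ\beta)$, which is the term $l=0$ of (\ref{wick}).

Otherwise the middle pair lies in $Q$. Every simple path from the left to the right terminal of $\alpha$ then enters $Q$ through $d$ and stays in $Q$ afterwards. Since every vertex lies on such a path, $\alpha=\alpha'\circ\alpha''$, where $\alpha''$ has the vertex set $Q\cup\{d\}$ and $\alpha'$ may be empty. In the same way $\beta=\beta''\circ\beta'$. Every edge of $\alpha''$ and of $\beta''$ meets $Q$, and so is canceled. The pattern is therefore an isomorphism of $(\alpha'')^*$ onto $\beta''$. Conversely, every such isomorphism gives a pattern with $n_0=r-1$. By Lemma \ref{lem:size}, each of them contributes $(1+O(N^{-1}))M_N(\alpha'\circ\beta')$. The number of these isomorphisms is the coefficient in (\ref{wick}).
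\end{proof}

The parallel connection $\alpha\parallel\beta$ is obtained by identifying the two left terminals and the two right terminals. Let $\mathcal Q$ be the set of networks whose interior is nonempty and connected and whose terminals are not adjacent. Removing the terminals shows that a network $\beta$ is determined by two pieces of data. These are the finite set $C(\beta)$ of colors of the edges between its terminals, and the multiplicities $n_\alpha(\beta)$ of its parallel components $\alpha\in\mathcal Q$. All finitely supported data occur, if we let $\jj$ correspond to the empty data. Moreover,
\begin{equation}\label{aut}
|\Aut\beta|=\prod_{\alpha\in\mathcal Q}n_\alpha(\beta)!\,|\Aut\alpha|^{n_\alpha(\beta)} .
\end{equation}
Write $Z(\zeta)=\sqrt NM_N(\zeta)_{12}$.

\begin{lemma}\label{lem:par}
Let $\alpha\in\mathcal Q$, and let $\beta$ be a network or $\jj$. Then, in $L^2$,
\[
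Z(\alpha)Z(\beta)=Z(\alpha\parallel\beta)+n_\alpha(\beta)\,|\Aut\alpha|\,Z(\beta\setminus\alpha)+O(N^{-1/2}),
\]
where $\beta\setminus\alpha$ is $\beta$ with one copy of $\alpha$ removed.
\end{lemma}

\begin{proof}
A pattern is now a matching between $r$ interior vertices of $\alpha$ and $r$ interior vertices of $\beta$. By Lemma \ref{lem:size}, it contributes $O(N^{(n_0-r)/2})$, and $n_0\le r$ as before. The empty pattern gives the first term. If $n_0=r>0$, then the matched vertices form a union of interior components in both networks, and all edges meeting them cancel. So the pattern is an isomorphism of $\alpha$ onto a component of $\beta$. There are $n_\alpha(\beta)|\Aut\alpha|$ of these, and each contributes $(1+O(N^{-1}))Z(\beta\setminus\alpha)$.
\end{proof}

\section{\bf Spectral and Entrywise Functions of Network Matrices}\label{sec:calc}

We first define the two maps of Section \ref{sec:results}.

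Formula (\ref{wick}) is the Wick product on the full Fock space (\ref{fock}); see (A1) in the Appendix. It identifies the complexification of $\R\one\oplus\cK_0$ with $L^2(\cM,\tau)$, where $\cM$ is generated by a semicircular system. Finite vectors are bounded operators, and the adjoint is induced by $*$. This defines $\xi^\op$. The image of $\R\one\oplus\cH_0$ consists of the self-adjoint vectors with real coordinates. By approximation with real polynomials and (A2), this image is closed under real Lipschitz functions.

Let $\Omega$ carry $\omega$ and independent Gaussian variables $g_\alpha\sim N(0,|\Aut\alpha|)$, $\alpha\in\mathcal Q$. Let $H_{n}^\alpha$ be the monic Hermite polynomials for the law of $g_\alpha$. Put
\begin{equation}\label{entdef}
\beta^\ent=\prod_{c\in C(\beta)}\omega^c\ \prod_{\alpha\in\mathcal Q}H^\alpha_{n_\alpha(\beta)}(g_\alpha).
\end{equation}
By (\ref{aut}), this extends to a unitary map of $\cK_0\oplus\R\jj$ onto $L^2(\Omega)$.

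\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Proof of (i).} It suffices to prove the convergence of inner products for basis vectors. For two networks it follows from Lemma \ref{lem:series} by taking the trace, because network matrices have zero diagonal. Next, $\langle I_N,M_N(\alpha)\rangle=0$. Lemma \ref{lem:size}, with all vertices free, gives $\langle J_N,M_N(\alpha)\rangle=O(N^{-1})$ in $L^2$. The last assertion of (i) follows by expanding $u$ in the orthonormal basis $\prod_{c\in C}\omega^c$. These products correspond to $\jj$ and to the networks without interior vertices.

\emph{Proof of (ii).} First let $\xi\in\R\one\oplus\cH_0$ be finite, and put $B_N=M_N(\xi)$. Fix a non-real $z$. For every finite $\eta\perp\jj$, Lemma \ref{lem:series} gives
\[
\nn{(z-B_N)M_N(\eta)-M_N((z-\xi)\cdot\eta)}\to0 .
\]
The resolvent of $B_N$ has operator norm at most $|\operatorname{Im}z|^{-1}$. Hence
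\[
\nn{M_N(\eta)-(z-B_N)^{-1}M_N((z-\xi)\cdot\eta)}\to0 .
\]
Let $\eta$ approach $(z-\xi)^{-1}$ in $L^2(\cM)$. Since $\xi$ is bounded, $(z-\xi)\cdot\eta$ approaches $\one$. We conclude that $(z-B_N)^{-1}\lto(z-\xi)^{-1}$. Linear combinations of resolvents are uniformly dense in $C_0(\R)$, so $f(B_N)\lto f(\xi)$ for all $f\in C_0(\R)$.

Let $\chi$ be continuous and compactly supported, with $0\le\chi\le1$, and equal to $1$ on $[-1,1]$ and on the spectrum of $\xi$. Then $B_N-B_N\chi(B_N)\lto\xi-\xi=0$. A Lipschitz function satisfies $|f(y)(1-\chi(y))|\le C|y(1-\chi(y))|$. It follows that $f(B_N)\lto f(\xi)$ for Lipschitz $f$.

The matrix $cJ_N$ has rank one, up to an error of operator norm $O(N^{-1/2})$. Adding it to $B_N$ changes the resolvent by $O(N^{-1/2})$ in the norm $\|\cdot\|$. So $f(B_N+cJ_N)\lto f(\xi)$ for $f\in C_0(\R)$. In particular $(1-\chi)(B_N+cJ_N)\lto0$, and the convergence extends to bounded continuous $f$.

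Finally, (A2) holds both for matrices and in $L^2(\cM)$. It allows us to pass from finite $\xi$ to arbitrary $A_N\lto\xi$.

\emph{Proof of (iii).} Multiplying $Z(\beta)$ by $\omega^c_{12}$ adds the color $c$ to $C(\beta)$ or removes it. Lemma \ref{lem:par} is the three-term recurrence of the polynomials $H^\alpha_n$. All the variables involved, including the error terms, are polynomials of bounded degree in the signs. By (A3), the errors tend to zero in every $L^q$, so these rules can be iterated.

Thus $Z(\beta)$ is given, up to $o(1)$ in every $L^q$, by (\ref{entdef}) with $\omega^c_{12}$ and $Z(\alpha)$ in place of $\omega^c$ and $g_\alpha$. Since $\E Z(\beta)=0$ for every network, the joint moments of the variables $\omega^c_{12}$ and $Z(\alpha)$ converge to those of $\omega^c$ and $g_\alpha$. These moments determine the law. So for any finite vectors $\zeta_l$, the variables $Z(\zeta_l)$ converge jointly to $\zeta_l^\ent$, in distribution and with their second moments.

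Now choose a pair $i\ne j$ uniformly at random, and let $\zeta\perp\one$ be finite. By the definition of $\lto$, the vector
\[
\sqrt N\big((A^1_N)_{ij},\dots,(A^k_N)_{ij},M_N(\zeta)_{ij}\big)
\]
converges to $(\xi_1^\ent,\dots,\xi_k^\ent,\zeta^\ent)$ in the quadratic Wasserstein distance. Hence the squared distance $\nn\cdot^2$ between the matrix in (iii) and $M_N(\zeta)$ tends to $\E(\Theta(\xi_1^\ent,\dots,\xi_k^\ent)-\zeta^\ent)^2$. This proves (iii).

\emph{Proof of (iv).} Let $\cS=\mathcal P\cap\cH$. Let $\cG$ be the intersection of $\cH$ with the closed span of the networks that are not prime. The involution preserves primality, so $\cH_0=\cS\oplus\cG$. The assertion about $\cS$ is part of (A1). Networks without interior vertices are prime, which gives the last assertion.

Let $\alpha$ be a series connection, and let $d$ separate its terminals. The terminals are not adjacent. Every interior vertex lies on a simple path between the terminals, and this path passes through $d$. So the interior is connected, and $\alpha\in\mathcal Q$. Thus $\alpha^\ent=g_\alpha$, and the image of $\cG$ lies in the closed linear span of the $g_\alpha$.
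\end{proof}

From now on we omit the superscripts $\op$ and $\ent$ inside $\tau$ and $\E$.

\section{\bf Convex Functionals of Eigenvalues and Matrix Entries}\label{sec:convex}

The reduction to two variables is a statement about an arbitrary orthogonal splitting.

\begin{lemma}\label{lem:two}
Let $\cH_0=\cS'\oplus\cG'$, with both summands nonzero. Let $F:\cH_0\to\R$ be convex and continuous, and let $G:\cH_0\to(-\infty,\infty]$ be convex. Assume that $V=\inf(F+G)$ is finite. For unit vectors $s\in\cS'$, $g\in\cG'$ and for $a,b\ge0$, put
\begin{align*}
F_s(a,b)&=\inf\{F(as+y):\ y\perp s,\ \|y\|\le b\},\\
G_g(b,a)&=\inf\{G(bg+y):\ y\perp g,\ \|y\|\le a\}.
\end{align*}
Then
\[
\inf_{s,g}\,\inf_{a,b}\big(F_s(a,b)+G_g(b,a)\big)\ \le\ V\ \le\ \sup_{s,g}\,\inf_{a,b}\big(F_s(a,b)+G_g(b,a)\big).
\]
\end{lemma}

\begin{proof}
Every vector can be written as $\xi=as+bg$, and then $F(\xi)\ge F_s(a,b)$ and $G(\xi)\ge G_g(b,a)$. This is the first inequality.

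The function $z\mapsto\inf_y(F(y+z)+G(y))$ is convex, finite at $0$, and bounded above near $0$. So it has a subgradient $\eta$ at $0$. This means that
\[
F(y)+G(y')\ge V+\langle\eta,y\rangle-\langle\eta,y'\rangle\quad\text{for all }y,y'.
\]
Write $\eta=a's-b'g$, with $a',b'\ge0$ and unit vectors $s\in\cS'$, $g\in\cG'$. If $y$ is admissible in the definition of $F_s(a,b)$, meaning that $y-as$ is orthogonal to $s$ and has norm at most $b$, then $\langle\eta,y\rangle\ge aa'-bb'$. If $y'$ is admissible in the definition of $G_g(b,a)$, then $-\langle\eta,y'\rangle\ge bb'-aa'$. The two bounds add up to zero. Hence $F_s(a,b)+G_g(b,a)\ge V$ for all $a,b$.
\end{proof}

We now place $M_0$ in the setting of Theorem \ref{thm:main}. Let $X_N$ be a GOE matrix whose off-diagonal entries are functions of the $\omega_{ij}$, independent of the $u_{ij}=u(\omega_{ij})$. Then $X_N\lto x\in\cS$. Arrange $\Lambda_N$ in increasing order, and let $O$ be the matrix of ordered eigenvectors of $X_N$. This does not change the joint law of $M_0$ and $(u_{ij})$. For bounded Lipschitz $f$, the convergence of quantiles gives
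\[
\nn{M_0-f(X_N)}^2\to\int(h-f)^2d\mu_{sc}.
\]
Hence $M_0\lto h=h(x)$.

Put
\begin{equation}\label{split2}
\cS'=\cS\ominus\R x,\qquad\cG'=\cG\oplus\R x .
\end{equation}
For every unit $s\in\cS'$, the pair $(x,s)$ is free semicircular. So $\cL$ is realized as a subspace $\cL_s\subset\R\one\oplus\cH_0$. For every unit $g\in\cG'$, the variable $g^\ent$ is standard Gaussian and independent of $u$, because $x^\ent$ is a Gaussian function of $\omega$ that is independent of $u$. By Theorem \ref{thm:main}(iii) and density, $L^2(g,u)$ is realized as a subspace of $\cH_0\oplus\R\jj$.

\begin{proof}[Proof of Theorem \ref{thm:convex}]
For $\xi=c\one+\xi_0+c'\jj$ with $\xi_0\in\cH_0$, define
\[
\cF(\xi)=\tau\varphi(h+c+\xi_0)+\frac\varepsilon2c'^2+\E\psi(c'+\xi_0,u).
\]
This functional is continuous and $\varepsilon$-strongly convex on $\cH$, so it has a unique minimizer $\xi_*$.

If $D_N\lto\xi$, then $\cF_N(D_N)\to\cF(\xi)$ in probability. Indeed, the quadratic term converges by Theorem \ref{thm:main}(i). The term containing $\psi$ is the inner product of $J_N$ with a matrix covered by (iii). Finally, by (A2), removing $c'J_N$ changes $\tr_N\varphi_0$ by at most $C\tr_N|J_N|=O(N^{-1/2})$, and after that (ii) applies.

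We claim that $\min\cF_N\to\min\cF$. Convolving $\varphi_0$ and $\psi(\cdot,u)$ with a smooth density supported in $[-\gamma,\gamma]$ changes both functionals uniformly by $O(\gamma)$. So we may assume that $\varphi_0'$ is bounded and Lipschitz, and that $\partial_1\psi$ is bounded and continuous. The gradient of $\cF_N$ with respect to $\langle\cdot,\cdot\rangle$ is
\[
\varphi_0'(M_0+D)+\varepsilon(M_0+D)+\big(N^{-1/2}\partial_1\psi(\sqrt ND_{ij},u_{ij})\big)_{i\ne j}.
\]
Take $D_N\lto\xi_*$. By Theorem \ref{thm:main}, $\nabla\cF_N(D_N)\lto\nabla\cF(\xi_*)=0$. Strong convexity gives
\[
0\le\cF_N(D_N)-\min\cF_N\le\frac{\|\nabla\cF_N(D_N)\|^2}{2\varepsilon},
\]
and the claim follows.

It remains to compute $\min\cF$. Apply Lemma \ref{lem:two} with the splitting (\ref{split2}) and
\[
F(\xi_0)=\inf_c\tau\varphi(h+c+\xi_0),\qquad G(\xi_0)=\inf_{c'}\big(\E\psi(c'+\xi_0,u)+\tfrac\varepsilon2c'^2\big).
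\]
Both functions are convex, finite, and bounded above on bounded sets, hence continuous.

Let $z=h+c+as+y$, and let $z'$ be its orthogonal projection onto $\cL_s$. Since $\varphi'(z')\in\cL_s$, inequality (A2) gives
\[
\tau\varphi(z)\ge\tau\varphi(z')+\langle\varphi'(z'),z-z'\rangle=\tau\varphi(z').
\]
The projection fixes $h$, $1$ and $s$, and does not increase $\|y\|$. Hence $F_s=\Phi$ for every $s$. Conditioning on $(g,u)$ and using Jensen's inequality shows in the same way that $G_g=\Psi$ for every $g$. So the two bounds in Lemma \ref{lem:two} coincide.
\end{proof}

\section{\bf Recovery of a Matrix from Its Entries}\label{sec:rec}

Put $D=M-M_0$ and $u=(m,e)$. For finite $\lambda$, the function (\ref{est}) equals (\ref{FN}) up to a term that does not depend on $D$, with
\[
\varphi_0(y)=|y|,\qquad\psi(y,u)=\lambda m(|y-e|-|e|).
\]

Let $\partial_1\subset\cL$ be the subdifferential at $0$ of $y\mapsto\tau|h+y|$. If $Q$ is the projection onto the kernel of $h$, then
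\[
\partial_1=\{\sgn h+w:\ w=QwQ,\ \|w\|_{\op}\le1\}.
\]
The point of $\partial_1$ nearest to $s/t$ is obtained by taking for $w$ the operator $QsQ/t$ with its spectrum clipped to $[-1,1]$. This point has trace zero, since $\nu$ and the semicircle law are symmetric. By (A1), $QsQ$ is semicircular with variance $1-\rho$ in the compressed algebra. Also $\tau(s\sgn h)=0$. Therefore $\dist^2(s,t\partial_1)$ is the expression minimized in the definition of $d_*(\rho)$.

Let $\partial_2\subset L^2(g,u)$ be the subdifferential at $0$ of $y\mapsto\E\,m|y-e|$. Its elements vanish on $\{m=0\}$, equal $-\sgn e$ on $\{m=1,\,e\ne0\}$, and are arbitrary with values in $[-1,1]$ elsewhere. The point nearest to $g/t$ has mean zero, and
\[
\dist^2(g,t\partial_2)=1-\delta+\delta\big(\kappa(1+t^2)+(1-\kappa)\E(|g|-t)_+^2\big).
\]
Put
\[
\delta_1=\inf_t\dist^2(s,t\partial_1)=d_*(\rho),\qquad\delta_2=\inf_t\dist^2(g,t\partial_2)=1-\delta+\delta d_1(\kappa).
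\]
The two cases of Theorem \ref{thm:rec} are $\delta_1+\delta_2<1$ and $\delta_1+\delta_2>1$.

\begin{proof}[Proof of Theorem \ref{thm:rec}]
\emph{Proof of (i).} Choose $t_1,t_2>0$, and the nearest points $w_1\in\partial_1$, $w_2\in\partial_2$, so that
\[
\|s-t_1w_1\|^2+\|g-t_2w_2\|^2<1 .
\]
Let $\beta_1$ be the angle between $s$ and $w_1$, and $\beta_2$ the angle between $g$ and $w_2$. Both are acute, and $\sin^2\beta_1+\sin^2\beta_2<1$. Thus $\sin\beta_1\sin\beta_2<\cos\beta_1\cos\beta_2$, and we can choose $\lambda\in(0,\infty)$ with
\begin{equation}\label{lam}
\|w_1\|\cos\beta_1>\lambda\|w_2\|\sin\beta_2,\qquad\lambda\|w_2\|\cos\beta_2>\|w_1\|\sin\beta_1 .
\end{equation}
The vectors $w_1,w_2$ are orthogonal to the constants, and $h$ is orthogonal to $1$ and $s$. The subgradient inequalities therefore give
\begin{align*}
\Phi(a,b)&\ge\tau\varphi(h)+\|w_1\|(a\cos\beta_1-b\sin\beta_1)-\varepsilon\|h\|b,\\
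\Psi(b,a)&\ge\lambda\|w_2\|(b\cos\beta_2-a\sin\beta_2).
\end{align*}
By (\ref{lam}), the sum is at least $\tau\varphi(h)$ for all $a,b\ge0$, once $\varepsilon$ is small. Theorem \ref{thm:convex} now shows that $\cF_N(0)-\min\cF_N\to0$ in probability. By strong convexity,
\[
\frac\varepsilon2\|\widehat M-M_0\|^2\le\cF_N(0)-\min\cF_N\to0 .
\]
If $\kappa=0$, then passing to $\lambda=\infty$ can only increase the minimum, and it does not change the value at $M_0$. So the same argument applies.

\emph{Proof of (ii).} Let $y_1$ be the projection of $s$ onto the polar cone of $\partial_1$. Let $y_2$ be the projection of $g$ onto the polar cone of $\partial_2$. By (A4),
\[
\langle y_1,s\rangle=\|y_1\|^2=\delta_1,\qquad\langle y_2,g\rangle=\|y_2\|^2=\delta_2,
\]
and the derivatives of the two convex functions in these directions are nonpositive. Since $\delta_1+\delta_2>1$, there are $a,b>0$ with
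\[
\frac ba>\sqrt{\frac{1-\delta_1}{\delta_1}},\qquad\frac ab>\sqrt{\frac{1-\delta_2}{\delta_2}} .
\]
Put $z_1=ay_1/\delta_1-\gamma h$ and $z_2=by_2/\delta_2$, with $\gamma>0$ small. Then $\langle z_1,s\rangle=a$ and $\|z_1-as\|\le b$. Likewise $\langle z_2,g\rangle=b$ and $\|z_2-bg\|\le a$. As $r\downarrow0$,
\begin{equation}\label{desc}
\tau|h+rz_1|+\E\psi(rz_2,u)\le\tau|h|-r\gamma\tau|h|+o(r).
\end{equation}
This is also true for $\lambda=\infty$, if $\psi$ is read as the constraint $my=0$. Indeed, for $\kappa=0$ one has $y_2=(1-m)g$.

Apply the upper bound of Lemma \ref{lem:two} to
\[
F(\xi_0)=\inf_c\tau|h+c+\xi_0|,\qquad G(\xi_0)=\inf_{c'}\E\psi(c'+\xi_0,u).
\]
The vectors $rz_1$ and $rz_2$ are available for every choice of $s$ and $g$, and (\ref{desc}) does not depend on that choice. We obtain $\xi\in\cH$ and $c_1>0$ with
\[
\tau|h+\xi|+\E\psi(\xi,u)\le\tau|h|-3c_1 .
\]
Take $D_N\lto\xi$. If $\lambda=\infty$, set the observed entries of $D_N$ to zero. By Theorem \ref{thm:main}(iii), this does not change the limit.

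For small $\varepsilon\ge0$, with probability tending to one, the value of (\ref{est}) at $M_0+D_N$ is smaller than its value at $M_0$ by at least $c_1$. On the other hand, on the set where it is finite, (\ref{est}) is Lipschitz near $M_0$ with respect to $\|\cdot\|$, uniformly in $N$. Hence no minimizer lies within a certain fixed distance of $M_0$.
\end{proof}

\section{\bf The Lov\'asz Number of a Random Graph}\label{sec:theta}

Put $q=1-p$ and $L=L(p)$. Let $m_{ij}=m(\omega_{ij})$ be the edge indicators of a graph $G_0$ with law $G(N,p)$. To bound $\vartheta$ from above, we look for a positive semidefinite matrix with diagonal close to $L$ and with entries $-N^{-1/2}$ at the non-edges. We first solve this problem in the limit.

\begin{lemma}\label{lem:feas}
For every $\eta>0$ there is $\xi\in\cH_0$ such that $\xi^\ent=-1$ on $\{m=0\}$ and $\tau\big((L+\xi)_-^2\big)\le\eta^2$.
\end{lemma}

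\begin{proof}
We apply Lemma \ref{lem:two} to $\cH_0=\cS\oplus\cG$. Let $F(\xi)=\tau((L+\xi)_-^2)$. Let $G(\xi)=0$ if $\xi^\ent=-1$ on $\{m=0\}$, and $G(\xi)=\infty$ otherwise. It suffices to find $a,b$ with $F_s(a,b)=G_g(b,a)=0$ for all $s$ and $g$.

Put $c=(T_+T_-)^{-1/2}$ and $y=c(s-\theta)_+-L$. Then $\tau(y)=0$ and $F(y)=0$. By (\ref{thetadef}),
\[
a:=\langle y,s\rangle=cq,\qquad\tau\big((s-\theta)_+^2\big)=q-\theta T_+ .
\]
Since $T_-=T_++\theta$, we get $\|y\|^2=c^2(q-\theta T_+-T_+^2)=c^2q-1$. Hence
\[
b^2:=\|y-as\|^2=c^2pq-1 .
\]

Next, let $y'=-1$ on $\{m=0\}$ and $y'=(q+bg)/p$ on $\{m=1\}$. Then $\E y'=0$, $G(y')=0$ and $\langle y',g\rangle=b$. Moreover,
\[
\|y'-bg\|^2=q+\frac{q^2+b^2}p-b^2=\frac qp(1+b^2)=c^2q^2=a^2 .
\]
So $y$ and $y'$ are admissible for the same pair $(a,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
Let $\xi$ be as in Lemma \ref{lem:feas}. Take $D_N\lto\xi$, and put $P_0=(LI_N+D_N)_+$. This matrix is positive semidefinite. Let $\Delta$ equal $P_0+J_N$ at the pairs $i\ne j$ that are not edges of $G_0$, and let it vanish elsewhere. By Theorem \ref{thm:main},
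\begin{equation}\label{approx}
\nn\Delta\le\eta+o(1),\qquad\E\,\frac1N\sum_i|(P_0)_{ii}-L|\le\eta+o(1).
\end{equation}

We correct the error $\Delta$ with the help of a few new edges. Fix a small $\gamma>0$. Let $G_1$ be an independent graph with law $G(N,\gamma)$ and edge indicators $m'_{ij}$. The union $G=G_0\cup G_1$ has law $G(N,p')$, where $p'=p+\gamma q$. Define
\[
\Delta'_{ij}=\Delta_{ij}\,(1-m'_{ij}/\gamma).
\]
Given $\Delta$, these entries are independent and centered for $i<j$. Hoeffding's inequality and a union bound over the $4^N$ pairs of sign vectors give
\[
\E\max_{\sigma,\sigma'\in\{\pm1\}^N}\sigma^T\Delta'\sigma'\le\frac{CN}\gamma\,\nn\Delta .
\]
By (A5), there is a diagonal matrix $\Lambda$ such that $\Lambda-\Delta'$ is positive semidefinite and $\E\tr_N\Lambda\le C\nn\Delta/\gamma$. Its entries are nonnegative, since $\Delta'$ has zero diagonal. Therefore
\[
P=P_0+\Lambda-\Delta'
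\]
is positive semidefinite. At a non-edge of $G$ we have $\Delta'_{ij}=\Delta_{ij}$, so $P_{ij}=-N^{-1/2}$ exactly.

Let $U=\{i:P_{ii}\le L+\gamma\}$. By (\ref{approx}) and Markov's inequality,
\begin{equation}\label{bad}
\E|U^c|/N\le C\eta/\gamma^2+o(1).
\end{equation}
Restrict $P$ to $U$, raise its diagonal entries to $L+\gamma$, and call the result $P'$. The matrix $(1+(L+\gamma)\sqrt N)I-\sqrt NP'$ has ones on the diagonal and at the non-edges. Hence
\begin{equation}\label{good}
\vartheta(G[U])\le1+(L+\gamma)\sqrt N .
\end{equation}

To treat $U^c$, let $B$ have zero diagonal, entries $1$ at the non-edges of $G$, and entries $-(1-p')/p'$ at the edges. Its entries above the diagonal are independent, centered and bounded. Fix $\beta\in(0,1/2)$. The unit vectors supported on at most $\beta N$ coordinates admit a $1/4$-net, taken within each support, with at most $(C/\beta)^{\beta N}$ points. By Hoeffding's inequality, with probability tending to one,
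\begin{equation}\label{small}
\vartheta(G[S])\le1+\|B_{S\times S}\|_{\op}\le1+C\sqrt{\beta N\log(e/\beta)}\quad\text{for all }|S|\le\beta N .
\end{equation}

By (A6), $\vartheta(G)\le\vartheta(G[U])+\vartheta(G[U^c])$. The law of $G$ does not depend on $\eta$, so we can let $\eta\to0$ in (\ref{bad}). Then (\ref{good}) and (\ref{small}) show that, with probability tending to one,
\[
\vartheta(G(N,p'))\le2+\Big(L(p)+\gamma+C\sqrt{\beta\log(e/\beta)}\Big)\sqrt N .
\]
Now fix $p'$, put $p=(p'-\gamma)/(1-\gamma)$, and let $\beta$ and $\gamma$ tend to zero. Since $L$ is continuous, we obtain $\vartheta(G(N,p'))\le(L(p')+o(1))\sqrt N$ in probability, for every $p'\in(0,1)$.

The complement of $G(N,p)$ has law $G(N,1-p)$. The upper bound for the complement, the inequality $\vartheta(G)\vartheta(\overline G)\ge N$, and (\ref{recip}) give the matching lower bound.
\end{proof}

\section{\bf Appendix}

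\noindent\textbf{(A1) Semicircular systems} \cite{NS,BKS}. Let $\mathcal P$ be a complex Hilbert space with an antiunitary involution $*$. For $\xi=\xi^*$, consider the sum of the creation and annihilation operators of $\xi$ on the full Fock space over $\mathcal P$. These operators generate a von Neumann algebra $\cM$ on which the vacuum state $\tau$ is a faithful trace, and $L^2(\cM,\tau)$ is the Fock space. Finite tensors are bounded operators. They multiply according to (\ref{wick}), and the adjoint reverses a tensor and applies $*$ to its factors. Orthonormal vectors fixed by $*$ are free standard semicircular elements. If a projection $Q$ is free from a standard semicircular $s$, then $QsQ$ is semicircular with variance $\tau(Q)$ with respect to the trace $\tau/\tau(Q)$.

\smallskip\noindent\textbf{(A2) Trace inequalities.} Let $y,z$ be self-adjoint elements of $L^2(\cM,\tau)$, or real symmetric matrices with $\tau=\tr_N$. The formula $\pi(A\times B)=\tau(1_A(y)1_B(z))$ defines a probability measure on $\R^2$. Integrating the corresponding scalar inequalities against $\pi$ gives
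\[
\|f(y)-f(z)\|\le\operatorname{Lip}(f)\,\|y-z\|,\qquad\tau\varphi(y)\ge\tau\varphi(z)+\tau\big(\varphi'(z)(y-z)\big).
\]
Here $\varphi$ is convex with at most quadratic growth, and $\varphi'$ is its right derivative. In particular, $y\mapsto\tau\varphi(y)$ is convex. For Lipschitz $\varphi$ it follows that $|\tau\varphi(y)-\tau\varphi(z)|\le\operatorname{Lip}(\varphi)\,\tau|y-z|$.

\smallskip\noindent\textbf{(A3) Hypercontractivity} \cite{OD}. A polynomial $Z$ of degree at most $k$ in independent fair signs satisfies $\|Z\|_{L^q}\le(q-1)^{k/2}\|Z\|_{L^2}$ for $q\ge2$.

\smallskip\noindent\textbf{(A4) Convex cones.} The directional derivative of a continuous convex function on a Hilbert space is the support function of its subdifferential. If $K$ is a closed convex cone and $y$ is the projection of a vector $s$ onto the polar cone of $K$, then $\langle y,s\rangle=\|y\|^2=\dist^2(s,K)$.

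\smallskip\noindent\textbf{(A5) Grothendieck's inequality} (see \cite{GV}). For a real symmetric matrix $A$, semidefinite duality and Grothendieck's inequality give
\[
\min_{\Lambda\text{ diagonal},\ \Lambda\succeq A}\Tr\Lambda\ =\max_{B\succeq0,\ B_{ii}=1}\Tr AB\ \le\ 2\max_{\sigma,\sigma'\in\{\pm1\}^N}\sigma^TA\sigma' .
\]

\smallskip\noindent\textbf{(A6) The Lov\'asz number} \cite{Lo,Kn}. Deleting edges does not decrease $\vartheta$, and $\vartheta$ is additive over disjoint unions. For a graph on $N$ vertices, $\vartheta(G)\vartheta(\overline G)\ge N$.

\end{document}
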